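\documentclass[10pt, a4paper]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Testing membership in solvable matrix groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

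\begin{abstract}
Let $G$ be a solvable subgroup of $\GL_n(\Q)$, given by generators. We give a deterministic algorithm that decides whether a matrix lies in $G$. When $G$ is polycyclic it runs in polynomial time, with $n$ part of the input. This covers all nilpotent groups and all solvable subgroups of $\GL_n(\Z)$. The time is also polynomial when $G$ is triangular, and when $n$ is fixed. For arbitrary solvable $G$ we show that the problem is at least as hard as identity testing for symbolic determinants. The algorithm rests on a congruence subgroup theorem with a level that can be computed in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the subgroup of $\GL_n(\Q)$ generated by matrices $g_1,\ldots,g_k$, and let $h\in\GL_n(\Q)$. The membership problem asks whether $h\in G$. Here the entries are written in binary, and both $n$ and $k$ are part of the input.

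By a theorem of Mihailova (\cite{mihailova}) this is undecidable already for $n=4$. For solvable $G$ it is decidable (Kopytov, \cite{kopytov}), and for polycyclic $G$ there are practical methods (\cite{ostheimer}, \cite{assmann}), which come without polynomial bounds. Babai, Beals, Cai, Ivanyos and Luks (\cite{bbcil}), building on work of Ge (\cite{ge}), solved the abelian case in polynomial time. Beals (\cite{beals}) extended this to a Las Vegas algorithm for abelian-by-finite groups. Efficient algorithms are also known inside abstract nilpotent groups of bounded class and rank (see \cite{mw}). How the bounds of \cite{bbcil} extend to nilpotent and solvable matrix groups was left open (cf. \cite{dong}, Section 1). We know of no earlier polynomial bound for membership in nilpotent matrix groups of unbounded class, or in general polycyclic matrix groups of fixed degree.

Here we prove that \emph{membership in polycyclic matrix groups over $\Q$, or over a number field, can be decided in deterministic polynomial time}. The same holds for all triangular groups over $\Q$, and for all solvable groups over $\Q$ of fixed degree (Theorem \ref{thm:main}, Corollary \ref{cor:main}). We do not obtain a polynomial bound for all solvable groups, and we prove that there is an obstacle. \emph{A deterministic polynomial time membership test for solvable subgroups of $\GL_n(\Q)$ of derived length at most $3$ would derandomize identity testing for symbolic determinants} (Theorem \ref{thm:hard}).

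The last stage of the method adapts an idea of de Graaf and Pavan (\cite{gp}), who compute the integral points of a unipotent algebraic group. They pass to a representation with a shorter flag, and record the information that is lost in an error map. Modulo a suitable subgroup this map becomes a homomorphism on a quotient group, and its kernel is found from a relation lattice.

We use an error map $\epsilon$ that records everything above the diagonal blocks. Its values lie in a Lie ring $L$. Modulo a suitable subgroup it again descends to a quotient of $G$, which is now abelian-by-finite, and on which it is a cocycle. The new difficulty is size. Relators of the quotient may be words of exponential length, and we cannot afford to evaluate them as matrices. We bound the order of the class of the cocycle without evaluating any relator. This gives an integer $M$, with polynomially many digits, such that errors only matter modulo $ML$ (Theorem \ref{thm:level}). Long words can be evaluated in the finite ring $L/ML$, and there the descent by relation lattices takes polynomial time.

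Section \ref{sect:error} introduces the error map, and Section \ref{sect:exa} gives an example. Section \ref{sect:torus} treats the abelian-by-finite quotient, with tools close to those of \cite{beals}. The integer $M$ is constructed in Section \ref{sect:level}. Sections \ref{sect:lattices} and \ref{sect:programs} contain subroutines for lattices and for kernels, which are assembled in Section \ref{sect:main}. The hardness result is proved in the last section.

\section{The error map}\label{sect:error}

Throughout, $G$ is solvable, $n\geq 2$, and the list $g_1,\ldots,g_k$ is closed under inverses. We write $s$ for the length of the input. An object is \emph{small} if its bit length is bounded by a polynomial in $s$. Unless another bound is stated, to \emph{compute} something means to do so deterministically in time polynomial in $s$. The following tasks are known to be solvable in deterministic polynomial time.
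\begin{enumerate}
\item[(F1)] Linear algebra over $\Q$ and $\Z$, including Hermite and Smith normal forms (\cite{kb}).
\item[(F2)] Finding the radical of a finite dimensional associative $\Q$-algebra, and the simple components of a semisimple one (\cite{fr}).
\item[(F3)] Deciding whether a finitely generated rational matrix group is finite (\cite{bbr}).
\item[(F4)] Finding a basis of the lattice of multiplicative relations among given non-zero elements of a given number field (\cite{ge}).
\item[(F5)] Testing membership in a solvable matrix group over a finite field, when the primes dividing its order are polynomially bounded (\cite{luks}).
\end{enumerate}

Let $\bG$ be the Zariski closure of $G$.

\begin{lemma}\label{lem:clear}
Let $\tau$ be a representation of $\bG$ defined over $\Q$, with the $\tau(g_i)$ given and small. Then $\tau(\bG(\Q))\subseteq\Q[\tau(G)]$. For a small $x\in\Q[\tau(G)]$ we can compute an expression of $x$ as a linear combination of words, and hence an integer $c>0$ with $cx\in\Z[\tau(G)]$.
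\end{lemma}
\begin{proof}
The first statement holds because linear subspaces are Zariski closed. The spans of the words of length at most $j$ increase strictly until they stabilize. So we can compute a basis of $\Q[\tau(G)]$ consisting of words of length less than $(\dim\tau)^2$, and solve a linear system.
\end{proof}

Let $V=\Q^n$ and let $J$ be the radical of $\Q[G]\subseteq\End(V)$. The subspaces $J^iV$ form a $G$-stable flag with semisimple factors. We compute a basis adapted to it, so that $\bG$ is block upper triangular. For a block upper triangular matrix $g$ we denote its block diagonal part by $\bar g$. The kernel of $g\mapsto\bar g$ on $\bG$ is the unipotent radical $\bU$, and the image $\overline{\bG}$ is reductive. As $G$ is solvable, the identity component of $\overline{\bG}$ is a torus $\bT$. We set
$$\fu=\log\bU(\Q),\qquad G^\circ=\{g\in G\mid \bar g\in\bT\}.$$

\begin{lemma}\label{lem:levi}
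We can compute a basis adapted to the flag for which $\overline{\bG}\subseteq\bG$.
\end{lemma}
\begin{proof}
Let $\fp_j$ be the space of rational matrices supported on or above the $j$-th block superdiagonal, and $P=1+\fp_1$. Call $y\in P$ good if $y\overline{\bG}y^{-1}\subseteq\bG$. We have to compute a good element. One exists, because $\bU$ has a reductive complement in $\bG$ defined over $\Q$ (\cite{mostow}), and this complement preserves a splitting of the flag.

The conjugation action of $\overline{\bG}$ on $\End(V)$ is semisimple. So by Lemma \ref{lem:clear} we can compute words $w$ and $z_w\in\Q$ such that $x\mapsto x^\natural=\sum z_w\bar wx\bar w^{-1}$ is the equivariant projection onto the fixed vectors. Taking $x=1$ gives $\sum z_w=1$. Define $\Phi:P\to P$ by
$$\Phi(x)=\exp\Big(\sum_w z_w\log(wx\bar w^{-1}x^{-1})\Big)\,x.$$
Suppose that $x=y(1+e)$ with $y$ good and $e\in\fp_j$. Then $\xi_w=\log(wy\bar w^{-1}y^{-1})$ lies in $\fu$. Modulo $\fp_{j+1}$ the elements of $\fp_j$ annihilate $\fp_1$ on both sides. Therefore, modulo $\fp_{j+1}$,
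$$\log(wx\bar w^{-1}x^{-1})\equiv\xi_w+\bar we\bar w^{-1}-e,\qquad
\Phi(x)\equiv\exp\Big(\sum z_w\xi_w\Big)\,y\,(1+e^\natural).$$
The last matrix is good, since $e^\natural$ commutes with $\overline{\bG}$. As $\fp_n=0$, it follows by induction that $\Phi^n(1)$ is good.

It remains to bound its size. Give weight $j$ to the entries on the $j$-th block superdiagonal. An entry of weight $j$ of $\Phi(x)$ is a polynomial of weighted degree at most $j$ in the entries of $x$. There is a small integer $c$ that is a common denominator of the coefficients of these polynomials, and that bounds the sum of their absolute values. By induction, the entries of weight $j$ of $\Phi^t(1)$ have denominator dividing $c^{tj}$ and absolute value at most $c^{tj}$.
\end{proof}

From now on we use such a basis. We define the \emph{error map} by
$$\epsilon(g)=\log(g\bar g^{-1}).$$
It sends $\bG(\Q)$ to $\fu$. For $x,y\in\fu$ write $g\cdot x=\bar gx\bar g^{-1}$ and $x*y=\log(\exp x\exp y)$. Then
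\begin{equation}\label{eq:cocycle}
\epsilon(gg')=\epsilon(g)*(g\cdot\epsilon(g')).
\end{equation}
Set $\nu=(n!)^3$ and $\{x,y\}=\nu^{-1}[x,y]$. Let $L$ be the smallest additive subgroup of $\fu$ that contains the $\epsilon(g_i)$ and is closed under $\{\ ,\ \}$ and under $x\mapsto g\cdot x$ for $g\in G$. We regard $L$ as a Lie ring with the bracket $\{\ ,\ \}$. Its additive group need not be finitely generated.

Brackets of length $n$ vanish in $\fu$. By Dynkin's formula, the coefficients of the shorter brackets in the Baker--Campbell--Hausdorff series have denominators dividing $\nu$. Hence $x*y-x-y$ is an integral combination of $\{\ ,\ \}$-brackets of length at least $2$ in $x$ and $y$, and
\begin{equation}\label{eq:comm}
x*y*(-x)*(-y)=\nu\{x,y\}+(\text{an integral combination of longer brackets}).
\end{equation}
So every subring of $L$ is a group under $*$, and $*$ descends to every quotient ring. The $t$-th power of $x$ is $tx$. By \eqref{eq:cocycle} we have $\epsilon(G)\subseteq L$.

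\begin{lemma}\label{lem:span}
We can compute a basis of $\fu$ that is contained in $L$.
\end{lemma}
\begin{proof}
The group $\exp(\mathbb{C}L)\overline{\bG}$ is closed and contains $G$, so $\Q L=\fu$. Choose a basis of the $\Q G$-module generated by the $\epsilon(g_i)$ among their images under words of length less than $n^2$. Then adjoin iterated brackets of lengths $2,\ldots,n-1$, keeping only linearly independent ones.
\end{proof}

\section{An example}\label{sect:exa}

Let $\sigma$ be a permutation matrix of order $o$, and let $G$ be generated by
$$g_1=\begin{pmatrix}4&0\\0&1\end{pmatrix}\oplus\sigma,\qquad
g_2=\begin{pmatrix}7&1\\0&1\end{pmatrix}\oplus 1 .$$
Every element of $G$ has the form
$$g=\begin{pmatrix}4^a7^b&x\\0&1\end{pmatrix}\oplus\sigma^a .$$
We get $\bar g$ by replacing $x$ with $0$. Identifying $\fu$ with $\Q$ we have $\epsilon(g)=x$ and $L=\Z[\frac1{14}]$. The kernel of $g\mapsto\bar g$ is the normal closure of $g_1g_2g_1^{-1}g_2^{-1}$. This commutator has error $3$, so the kernel is $\exp(3L)$. Modulo $3L$ the error map depends only on $\bar g$, and it equals $b$. So a matrix of the above form lies in $G$ if and only if $x\in L$ and $x\equiv b\bmod 3L$. The main algorithm has the same three ingredients: a computation in an abelian-by-finite quotient, a test for membership in $L$, and a congruence.

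A common first step in computing with solvable linear groups is to pass to a subgroup of finite index in $G^\circ$. Here $G^\circ$ is given by $o\mid a$. So every generating set of such a subgroup contains a matrix with at least $o$ binary digits, and $o$ can be superpolynomial in $n$. This is why we never write down generators of $G^\circ$ as matrices.

\section{The torus}\label{sect:torus}

Let $Y=V\oplus\fu$ and $d=\dim Y$. We let $g$ act on $Y$ by $\rho(g)(v,x)=(\bar gv,g\cdot x)$, and we set
$$R=\Z[\rho(G)],\qquad \cC=\Q[\rho(G^\circ)].$$
Note that $L$ is an $R$-module. The algebra $\cC$ is commutative and semisimple, so it is a direct sum of number fields $F_i$. We denote the identity of $F_i$ by $e_i$, and the centralizer of $\cC$ in $\End(Y)$ by $\cC'$.

Let $p$ be the least odd prime dividing no denominator in the $g_i$, and let $m=|\GL_n(\F_p)|$. This is a small integer. The next lemma is standard (cf. \cite{dixon}).

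\begin{lemma}\label{lem:index}
The index $[G:G^\circ]$ divides $m$. For every odd prime $q$, reduction modulo $q$ is injective on torsion groups of invertible matrices over $\Z_{(q)}$.
\end{lemma}
\begin{proof}
If $g\equiv1\bmod q$, then the group generated by the eigenvalues of $g$ consists of $q$-adic numbers congruent to $1$ modulo $q$. As $q$ is odd, it is torsion free. Hence the Zariski closure of $\langle g\rangle$ is connected. Both statements follow.
\end{proof}

\begin{lemma}\label{lem:C}
We can compute $\cC'$, $\cC$ and the $e_i$.
\end{lemma}
\begin{proof}
Under conjugation by $\rho(G)$ the module $\End(Y)$ is semisimple. Since $\bT$ is connected, $G^\circ$ acts trivially on a submodule if and only if $G$ acts on it as a finite group. So $\cC'$ is the sum of the isotypic components on which $G$ acts as a finite group. We find these by (F2) and (F3). By the double centralizer theorem $\cC$ is the centralizer of $\cC'$, and (F2) gives the $e_i$.
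\end{proof}

Let $G_i$ consist of the $g\in G$ for which $\rho(g)$ centralizes $F_i$. Its cosets correspond to distinct isomorphisms from $F_i$ to one of the fields $F_j$, and there are at most $\dim\cC\leq d$ of those. So by Schreier's lemma we can compute a generating set $S_i$ of $G_i$, closed under inverses and consisting of words of length less than $2d$. The group $G_i$ acts $F_i$-linearly on $e_iY$. Taking determinants over $F_i$ gives a homomorphism $\delta_i:G_i\to F_i^\times$. With $d_i=\dim_{F_i}e_iY$ we have
\begin{equation}\label{eq:det}
\delta_i(g)=(e_i\rho(g))^{d_i}\quad\text{whenever }\rho(g)\in\cC .
\end{equation}

\begin{lemma}\label{lem:test}
Let $\varphi$ be a homomorphism from $F_i^\times$ to a torsion free abelian group, not vanishing on $e_i\rho(G^\circ)$. Then $\varphi(e_i\rho(g^m))\neq0$ for some $g\in S_i$.
\end{lemma}
\begin{proof}
By \eqref{eq:det}, $\varphi\circ\delta_i$ is non-zero on $G^\circ\subseteq G_i$, and hence on some $g\in S_i$. Now apply \eqref{eq:det} to $g^m\in G^\circ$.
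\end{proof}

Let $\pi$ be the sum of those $e_i$ for which $G^\circ$ acts non-trivially on $e_iY$. It commutes with $R$, and $1-\pi$ projects onto the vectors fixed by $G^\circ$. We set
$$\fk=\pi\fu+[\fu,\fu],\quad K=L\cap\fk,\quad N=G\cap\exp\fk,\quad Q=G/N,\quad A=G^\circ/N .$$
Since $G^\circ$ acts trivially on $\fu/\fk$, the map $g\mapsto(\epsilon(g)+\fk,\bar g)$ embeds $A$ in $(\fu/\fk)\times\bT(\Q)$. So $A$ is a finitely generated abelian group. By Lemma \ref{lem:index} the order of its torsion subgroup divides $m$.

We call $h$ \emph{admissible} if the following hold: $h$ is block upper triangular, $\epsilon(h)\in\fu$, the matrix $\bar h$ normalizes $\fu$ and $\fk$, the operator $\rho(h)$ normalizes $\cC'$, and $\tilde G=\langle G,h\rangle$ induces a finite group on $\cC'$. Every element of $G$ is admissible, and we can test admissibility by (F1) and (F3).

\begin{proposition}\label{prop:theta}
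Let $h$ be admissible. We can compute $b\geq1$, bounded by a polynomial in $s$, and the images of the generators under a homomorphism $\theta:\tilde G\to\Q^b\rtimes\GL_b(\Q)$ with the following properties.
\begin{enumerate}
\item $\theta(G^\circ)$ consists of translations, and $\theta(N)=1$.
\item If $g\in\tilde G$ and $\theta(g)=1$, then $\epsilon(g)\in\fk$ and $\bar g$ has finite order.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $\rho(\tilde G)$ normalizes the centre $\cC$ of $\cC'$. As above we get subgroups $\tilde G_i$ of index at most $d$, and homomorphisms $\delta_i:\tilde G_i\to F_i^\times$ satisfying \eqref{eq:det}. Applying (F4) to the images of the Schreier generators, we identify $\delta_i(\tilde G_i)$ modulo torsion with a group $\Z^{b_i}$. Inducing to $\tilde G$ gives a homomorphism $\tilde G\to\Z^{b_i}\wr\mathrm{Sym}(\tilde G/\tilde G_i)$. This is an affine action whose linear parts are permutation matrices. Let $\theta$ be the direct sum of these actions, of the action $x\mapsto g\cdot x+\epsilon(g)$ on $\fu/\fk$, and of the trivial action on $\Q$.

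Since $\rho(G^\circ)$ centralizes $\cC$, the group $G^\circ$ lies in all conjugates of $\tilde G_i$. Together with $\rho(N)=1$ this gives (1). Suppose that $\theta(g)=1$. Then $\epsilon(g)\in\fk$. Some positive power $g'$ of $g$ centralizes $\cC'$, so $\rho(g')\in\cC$. All $\delta_i(g')$ are roots of unity, so $\rho(g')$ has finite order by \eqref{eq:det}.
\end{proof}

Taking $h=1$, we see that $A$ has rank at most $b$.

\section{A congruence subgroup}\label{sect:level}

In this section $b$ is the number obtained for $h=1$. We identify $N$ with the subset $\log N=\epsilon(N)$ of $K$. Since $\rho(N)=1$, every $R$-module is a $Q$-module. We shall use the standard fact that if a $1$-cocycle is a coboundary on a subgroup of finite index $t$, then $t$ times the cocycle is a coboundary.

The first lemma is an effective relative of the vanishing theorems for cohomology in \cite{robinson}. The classical argument uses a central element. We have no small central element, so we use short words with small powers that commute with enough elements.

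\begin{lemma}\label{lem:cohom}
We can compute an integer $M_1>0$ with $M_1\pi\in R$ such that, for every $R$-module $W$ and every cocycle $\zeta:Q\to W$, the cocycle $M_1\pi\zeta$ is a coboundary.
\end{lemma}
\begin{proof}
The group $B=A^m$ is free abelian of rank at most $b$, and it is normal in $Q$. The index of $B^m$ in $Q$ divides $m^{2b+2}$.

Let $e_i$ be a summand of $\pi$. As $\bT$ is connected, $e_i\rho(G^\circ)$ is infinite. Apply Lemma \ref{lem:test} to the quotient of $F_i^\times$ by its finite torsion subgroup. It shows that for some $g\in S_i$ no eigenvalue of $\rho(g)$ on $e_iY$ is a root of unity. So we can compute $g\in S_i$ such that $\rho(g)^j-1$ is invertible on $e_iY$ for $1\leq j\leq2b^2$. Let $a_j\in e_i\Q[\rho(g)]$ be its inverse, extended by zero on $(1-e_i)Y$. It commutes with $\cC$. By Lemma \ref{lem:clear} we compute one integer $c>0$ such that $ca_j\in R$ for all $i$ and $j$. Then $ce_i\in R$ as well.

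Suppose that $x\in A$ commutes in $Q$ with $g^j$, where $1\le j\leq2b^2$. The cocycle identity gives
$$(g^j-1)\zeta(x)=(x-1)\zeta(g^j)=(x-1)(1+g+\cdots+g^{j-1})\zeta(g).$$
Multiplying by $ca_j$ we get
\begin{equation}\label{eq:cob}
ce_i\,\zeta(x)=(x-1)\,ca_1\zeta(g).
\end{equation}
Both sides are cocycles on $A$, so \eqref{eq:cob} holds on the subgroup generated by all such $x$.

We claim that this subgroup contains $B^m$. Conjugation by $g$ makes $B$, written additively, a module for the cyclic group $C_m$. Write $1=\sum_{j\mid m}\eta_j$, where $\eta_j\in\Q[C_m]$ is the idempotent belonging to the $j$-th cyclotomic field. Then $m\eta_j\in\Z[C_m]$, and $g^j$ fixes $m\eta_jB$ pointwise. If $m\eta_jB\neq0$, then the degree of that field is at most $b$. The degree is at least $\sqrt{j/2}$, so $j\leq2b^2$. The claim follows from $mB\subseteq\sum_j m\eta_jB$.

Summing \eqref{eq:cob} over $i$ shows that the cocycle $c\pi\zeta$ is a coboundary on $B^m$. We take $M_1=cm^{2b+2}$.
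\end{proof}

Put $L'=L\cap[\fu,\fu]$. By \eqref{eq:cocycle}, $\epsilon$ induces a cocycle $G\to L/L'$.

\begin{lemma}\label{lem:dense}
We can compute an integer $M_2>0$ with the following property. If $\varphi:L/L'\to W$ is a homomorphism of $R$-modules and $\varphi\circ\epsilon$ is a coboundary, then $M_2\varphi=0$.
\end{lemma}
\begin{proof}
Let $\tau$ be the direct sum of $\rho$ and the representation $(x,t)\mapsto(g\cdot x+t\epsilon(g),t)$ of $\bG$ on $\fu/[\fu,\fu]\oplus\Q$. Since $\bar g_i\in\bG(\Q)$, Lemma \ref{lem:clear} gives $M_2$ and integers $z_{iw}$ with $M_2(\tau(g_i)-\tau(\bar g_i))=\sum_wz_{iw}\tau(w)$, where $w\in G$. This says that
$$\sum_w z_{iw}=0,\qquad\sum_wz_{iw}\rho(w)=0,\qquad\sum_wz_{iw}\epsilon(w)\equiv M_2\epsilon(g_i)\bmod L'.$$
So if $\varphi(\epsilon(w))=(\rho(w)-1)v$ for all $w$, then $M_2\varphi(\epsilon(g_i))=0$. The $\epsilon(g_i)$ generate the $R$-module $L/L'$.
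\end{proof}

Consider the set $N_1=N+\{L,K\}$. It is an additive group, because $*$ is addition on $K/\{L,K\}$. It is stable under conjugation by $G$. For $x\in L$, conjugation by $\exp x$ equals $\sum_{j<n}\nu^j\{x,\cdot\}^j/j!$, which is trivial on $K/\{L,K\}$. So $N_1$ is an $R$-submodule of $K$.

\begin{proposition}\label{prop:top}
We can compute an integer $M_3>0$ with $M_3K\subseteq N_1$.
\end{proposition}
\begin{proof}
We prove three inclusions. First, by \eqref{eq:cocycle} the error map induces a cocycle
$$\hat\epsilon:Q\longrightarrow L/(N+L').$$
By Lemma \ref{lem:cohom}, $M_1\pi\hat\epsilon$ is a coboundary. So $M_2M_1\pi L\subseteq N+L'$ by Lemma \ref{lem:dense}. As $(1-\pi)\fk\subseteq[\fu,\fu]$, we obtain
\begin{equation}\label{eq:one}
M_1M_2K\subseteq N+L'.
\end{equation}

Second, $\fu$ is a semisimple $\Q R$-module, so we can compute an $R$-linear projection $\chi$ of $\fu$ onto $[\fu,\fu]$. Using the brackets of the basis of Lemma \ref{lem:span}, we compute $c>0$ with $c\chi(\epsilon(g_i))\in\{L,L\}$ for all $i$. Since $L=\sum_iR\epsilon(g_i)+\{L,L\}$, we get
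\begin{equation}\label{eq:two}
cL'\subseteq c\chi(L)\subseteq\{L,L\}.
\end{equation}

Third, $G^\circ$ acts trivially on $L/K$. So $\epsilon$ induces a $G$-equivariant homomorphism $G^\circ\to L/K$. Let $W$ be its cokernel. The cocycle $G\to W$ induced by $\epsilon$ vanishes on $G^\circ$, so $m$ times it is a coboundary. By Lemma \ref{lem:dense}, $mM_2W=0$. Hence for $x,y\in L$ there are $a,a'\in G^\circ$ with
$$\epsilon(a)\equiv mM_2x,\qquad\epsilon(a')\equiv mM_2y\pmod K .$$
Let $I=\{L,K\}+(L\cap\pi\fu)$. This is an ideal of $L$, and $G^\circ$ acts trivially on $L/I$. So $\epsilon$ induces a homomorphism $G^\circ\to(L/I,*)$. The commutator of $a$ and $a'$ lies in $N$, because $A$ is abelian. By \eqref{eq:comm}, and since $\{L,L\}\subseteq K$, its error is $\nu(mM_2)^2\{x,y\}$ modulo $I$. Thus $\nu(mM_2)^2\{L,L\}\subseteq N+I$.

The element $\kappa=M_1(1-\pi)$ of $R$ kills $L\cap\pi\fu$, so it maps $N+I$ into $N_1$. Further, $(1-\pi)\fu$ is a subalgebra, and $\kappa x\equiv M_1x\bmod K$ for $x\in L$. Hence
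$$\kappa\{\kappa x,\kappa y\}=M_1\{\kappa x,\kappa y\}\equiv M_1^3\{x,y\}\bmod\{L,K\},$$
and therefore
\begin{equation}\label{eq:three}
\nu(mM_2)^2M_1^3\{L,L\}\subseteq N_1 .
\end{equation}
We let $M_3$ be the product of the multipliers in \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three}.
\end{proof}

\begin{theorem}\label{thm:level}
For every finitely generated solvable $G\leq\GL_n(\Q)$ we can compute, in polynomial time, an integer $M>0$ such that $\exp(MK)\subseteq G$.
\end{theorem}
\begin{proof}
Let $\Ad$ denote the conjugation action of $\bG$ on $\fu$, and $R'=\Z[\Ad(G)]$. By Lemma \ref{lem:clear} the operators $\Ad(g_i)-\Ad(\bar g_i)$ and $\{\epsilon(g_i),\cdot\}$ lie in $\Q R'$, and we compute $c>0$ that multiplies all of them into $R'$. Each of them maps every term of the lower central series of $\fu$ into the next one, while $R'$ preserves these terms. So the ring $R''$ that they generate together with $R'$ satisfies $c^nR''\subseteq R'$. It contains the $\Ad(\bar g_i)$. Hence the set of $x\in L$ with $\{x,\cdot\}\in R''$ has the closure properties that define $L$, and so it equals $L$.

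The set $N_2=N+\{K,K\}$ is an $R'$-module. Therefore $c^n\{L,N_2\}\subseteq N_2$. Let $I_0=K$ and $I_{j+1}=\{L,I_j\}$. Starting from Proposition \ref{prop:top} and bracketing repeatedly with $c^nL$, we get $M_3c^{nj}I_j\subseteq N_2+I_{j+1}$. As $I_n=0$, this shows that
$$M_4K\subseteq N+\{K,K\},\qquad\text{where } M_4=\prod_{j=0}^{n-1}M_3c^{nj}.$$

Now let $K_1=K$, $K_{j+1}=\{K,K_j\}$ and $t_j=\nu^{j-1}M_4^j$. We show by induction that
$$t_jK_j\subseteq(N\cap K_j)+K_{j+1}.$$
The right hand side is an additive group, and the case $j=1$ has just been proved. Let $x\in K$ and $y\in K_j$. Choose $x'\in N$ congruent to $M_4x$ modulo $K_2$, and $y'\in N\cap K_j$ congruent to $t_jy$ modulo $K_{j+1}$. By \eqref{eq:comm} their commutator lies in $N\cap K_{j+1}$, and it is congruent to $t_{j+1}\{x,y\}$ modulo $K_{j+2}$. This completes the induction.

The $K_j$ form a central series of the group $(K,*)$, with $K_n=0$. So $N*K_{j+1}$ is normal in $N*K_j$, and the quotient has exponent dividing $t_j$. With $M=t_1\cdots t_{n-1}$, the $M$-th power $Mx$ of every $x\in K$ lies in $N$.
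\end{proof}

\begin{corollary}\label{cor:fg}
If $G$ is polycyclic, then the additive group of $L$ is finitely generated.
\end{corollary}
\begin{proof}
In this case $N$ is a finitely generated unitriangular group. So its elements, and their logarithms, have bounded denominators. As $MK\subseteq N$, the group $K$ is finitely generated. The group $L/K$ is generated by the $G$-orbits of the classes of the $\epsilon(g_i)$, and these orbits are finite.
\end{proof}

\section{Lattices in the Lie ring}\label{sect:lattices}

Let $R_j$ be the $\Z$-span of the $\rho(w)$, where $w$ runs over the words of length at most $j$. Let $L_j$ be the subring of $L$ generated by the sets $R_j\epsilon(g_i)$. We can find bases of these lattices in time polynomial in $s$ and $j$, by taking a Hermite normal form after each multiplication or bracket. Indeed, every lattice that occurs is generated by vectors of polynomial size with a common denominator of polynomial size. Set $r=d^2$. Then $R_r$ spans $\Q R$, and $L_r$ spans $\fu$.

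\begin{lemma}\label{lem:div}
For every integer $t>0$ we have $R=R_r+tR$ and $L=L_r+tL$. If $G$ is polycyclic, then $L=L_r$.
\end{lemma}
\begin{proof}
For a prime $\ell$, the $\F_\ell$-algebra $R/\ell R$ has dimension at most $r$. So it is spanned by words of length at most $r$. Hence $R/R_r$ is divisible, which is the first equality. The second follows because $tL$ is an ideal. In the polycyclic case $L/L_r$ is divisible and, by Corollary \ref{cor:fg}, finitely generated. So it is zero.
\end{proof}

Let $E$ be the field generated by the eigenvalues of the elements of $G^\circ$. It is Galois over $\Q$ and it splits $\cC$. Its Galois group faithfully permutes the weights of $\bT$ on $V$, so $[E:\Q]\leq n!$. If $G$ is not polycyclic, we assume that an integer $\Delta\geq[E:\Q]$ is given. If $G$ is polycyclic, we set $\Delta=1$.

\begin{proposition}\label{prop:degree}
For an integer $t>0$, a basis of $L\cap t^{-1}L_r$ can be found in time polynomial in $s$, $\Delta$ and $\log t$.
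\end{proposition}
\begin{proof}
By Lemma \ref{lem:div} we may assume that $\Delta\geq[E:\Q]$. In this proof \emph{bounded} means bounded by a fixed polynomial in $s$, $\Delta$ and $\log t$. It suffices to show that $L\cap t^{-1}L_r\subseteq L_j$ for a bounded $j$. This can be checked locally. So let $\ell$ be a prime, and let $\cO\subset E$ be a valuation ring above $\ell$, with uniformizer $\varpi$ and normalized valuation $v$. We show that $L\cap t^{-1}L_r\subseteq\cO L_j$, with a bound on $j$ that does not depend on $\ell$.

If $x\in E^\times$ has absolute logarithmic height $H$, then $|v(x)|\leq\Delta H/\log2$. For each ring homomorphism $\alpha:\cC\to E$ let $f_\alpha$ be the corresponding primitive idempotent of $E\cC$. It is obtained by Lagrange interpolation from a small primitive element of one of the $F_i$. So its entries have height polynomial in $s$. The same is true of small rational combinations of these entries, and of determinants of polynomial order formed from such combinations. All these numbers are therefore zero or of bounded valuation.

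Let $f$ be the sum of the $f_\alpha$ for which $v\circ\alpha$ does not vanish on $\rho(G^\circ)$. The $\cO$-module $(1-f)\cO R$ lies in the $\cO$-span of the $f_\alpha\rho(g)$, where $g$ runs over a transversal of $G^\circ$. So it is finitely generated. By Lemma \ref{lem:div} and Nakayama's lemma, it equals $(1-f)\cO R_r$. Let $D$ be the ideal of the Lie algebra $E\fu$ generated by $fE\fu$. Then it follows that
$$L\subseteq\cO L_r+D .$$
So it is enough to show that $D\cap t^{-1}\cO L_r\subseteq\cO L_j$.

The space $D$ has a basis of brackets $\{y_1,\{y_2,\ldots,\{y_{u-1},fy_u\}\ldots\}\}$, where $1\le u<n$ and the $y_i$ belong to a fixed small basis of $L_r$. By Cramer's rule there is a bounded $a\ge 0$ such that the coordinates, in this basis, of all elements of $D\cap t^{-1}\cO L_r$ have valuation at least $-a$. Since $R_jL_r\subseteq L_{j+r}$, it remains to prove that $\varpi^{-a}f_\alpha\in\cO R_j$, with $j$ bounded, for each summand $f_\alpha$ of $f$.

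Let $F_i$ be the field through which $\alpha$ factors. By Lemma \ref{lem:test} there is $g\in S_i$ with $v(\alpha(\rho(g^m)))>0$. Then $\rho(g)$ commutes with $f_\alpha$, and all its eigenvalues on $f_\alpha EY$ have positive valuation. So its characteristic polynomial on that space is a power of the variable modulo $\varpi$. By the Cayley--Hamilton theorem, $f_\alpha=\varpi zf_\alpha$, where $z$ is a polynomial over $\cO$ of degree at most $d$ in $\rho(g)^{-1}$. Thus $z\in\cO R_{2d^2}$. Expanding $f_\alpha$ in a basis of words shows that $\varpi^{a'}f_\alpha\in\cO R_r$ for a bounded $a'\ge0$. Hence
$$\varpi^{-a}f_\alpha=z^{a+a'}\varpi^{a'}f_\alpha\in\cO R_{2d^2(a+a')+r}.\qedhere$$
\end{proof}

\section{Straight-line programs}\label{sect:programs}

We represent elements of $G$ by a straight-line program. This is a list of instructions, each of which names a generator, the product of two earlier values, or the inverse of an earlier value. All elements that we construct share one program, which grows as the algorithm proceeds. The next lemma uses the usual method for kernels. Its abelian cases are the relation lattice step of \cite{gp}.

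\begin{lemma}\label{lem:kernel}
Let $H$ be the normal closure in $G$ of a set $S$ given by a small program. Let $\psi:H\to X$ be a homomorphism that can be evaluated on programs in polynomial time, and whose kernel is normal in $G$. Assume one of the following.
\begin{enumerate}
\item[(a)] $X=\GL_e(\F_q)$, and $e$, $q$ and the primes dividing $|\psi(H)|$ are polynomially bounded.
\item[(b)] $X=\Q^e$, and the images of all conjugates of elements of $S$ are small and have a small common denominator.
\item[(c)] $X$ is a finite abelian group with a small relation matrix.
\end{enumerate}
Then in polynomial time we can decide whether a given $x\in X$ lies in $\psi(H)$, and if so find a preimage. We can also compute a set $S'$ whose normal closure is $\ker\psi$. In case (c), both $|S'|-|S|$ and the number of new instructions per constructed element are bounded by a polynomial in $s$ that does not depend on $S$.
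\end{lemma}
\begin{proof}
We build a list $y_1,\ldots,y_l$ in $H$. As long as some element of $S$, or some $g_iy_jg_i^{-1}$, has image outside the group generated by the $\psi(y_j)$, we append it. The test uses (F5) or (F1). In cases (a) and (c) there are at most $\log_2|X|$ steps. In case (b) each step raises the rank of a lattice or at least halves its covolume, so Hadamard's inequality bounds the number of steps by a polynomial. At the end the $\psi(y_j)$ generate $\psi(H)$.

Next we need defining relators for $\psi(H)$, and a way to express its elements in the generators. In cases (b) and (c) both come from (F1). The relators are the commutators and a basis of the relation lattice. In case (a) we use (F5) to compute the derived series by normal closures, and we refine it to a composition series. We add preimages of the resulting polycyclic generators to the list. The factors have polynomially bounded order, so the exponents of an element are found by trial, again using (F5). This also gives a power-conjugate presentation, together with expressions for the old generators.

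For $x\in H$ let $\tilde x$ be the expression in the $y_j$ so obtained, with $\psi(\tilde x)=\psi(x)$. Let $S'$ consist of the relators evaluated at the $y_j$, and of the elements $x\tilde x^{-1}$ for $x\in S$ and for $x=g_iy_jg_i^{-1}$. Its normal closure $H'$ lies in $\ker\psi$. Modulo $H'$ the $y_j$ generate a normal subgroup containing $S$, so they generate $H/H'$. They also satisfy the relators. Hence $H'=\ker\psi$. The last statement is clear from the construction.
\end{proof}

\section{The main algorithm}\label{sect:main}

Let $h$ be admissible, let $\theta$ be as in Proposition \ref{prop:theta}, and let $M$ be as in Theorem \ref{thm:level}. Let $q$ be the least odd prime dividing no denominator in the $g_i$, in $h^{\pm1}$, or in their images under $\theta$. Write $\bar L=L/ML$, and let $\bar L=\bar L^1\supseteq\cdots\supseteq\bar L^n=0$ be its lower central series as a Lie ring.

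We define groups $\Gamma_0,\ldots,\Gamma_{n+2}$, and a homomorphism $\psi_j$ on each $\Gamma_{j-1}$. Let $\Gamma_0=\tilde G$, and let $\psi_1$ be the linear part of $\theta$. Let $\Gamma_1=\ker\psi_1$, and let $\psi_2:\Gamma_1\to\Q^b$ be the restriction of $\theta$. Let $\Gamma_2=\ker\psi_2$, and let $\psi_3(g)$ be $\bar g$ modulo $q$. For $j\geq1$ let
$$\Gamma_{j+2}=\{\exp x\mid x\in K,\ x+ML\in\bar L^j\},$$
and let $\psi_{j+3}:\Gamma_{j+2}\to\bar L^j/\bar L^{j+1}$ be induced by the error map.

By Proposition \ref{prop:theta} and Lemma \ref{lem:index} we have $\ker\psi_3\subseteq\exp\fk$ and $G\cap\ker\psi_3=N$. So, setting $H_j=G\cap\Gamma_j$, the group $H_j$ is the kernel of $\psi_j$ on $H_{j-1}$ for every $j$. All $H_j$ are normal in $G$.

\begin{algorithm}[Membership]\label{alg:main}
\mbox{}\\
{\bf Input:} generators of a solvable group $G\leq\GL_n(\Q)$, the integer $\Delta$, and $h\in\GL_n(\Q)$.\\
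{\bf Output:} true if $h\in G$, and false otherwise.
\begin{enumerate}
\item Compute the flag and the basis of Lemma \ref{lem:levi}, and write the $g_i$ and $h$ in this basis. Compute $\fu$, $\cC$, $\fk$ and $M$.
\item If $h$ is not admissible, or if $\epsilon(h)\notin L$, return false.
\item Compute $\theta$, $q$, and the ring $\bar L$ with the action of the $g_i$. Set $w=1$.
\item For $j=1,\ldots,n+2$ do the following.
\begin{enumerate}
\item If $\psi_j(hw^{-1})\notin\psi_j(H_{j-1})$, return false.
\item Find $w'\in H_{j-1}$ with $\psi_j(w')=\psi_j(hw^{-1})$, and replace $w$ by $w'w$.
\item Compute a set whose normal closure is $H_j$.
\end{enumerate}
\item Return true.
\end{enumerate}
\end{algorithm}

Steps 2, 3 and 4 are carried out as follows.

\begin{enumerate}
\item[2.] We find $t>0$ with $t\epsilon(h)\in L_r$ and apply Proposition \ref{prop:degree}.

\item[3.] By Lemma \ref{lem:div}, $\bar L=L_r/M(L\cap M^{-1}L_r)$. If $x\in L$ and $tx\in L_r$, then we find a representative of $x$ in $L_r$ by solving $x=y+Mz$ with $y\in L_r$ and $z\in L\cap(tM)^{-1}L_r$. This gives the class of $\epsilon(h)$, and the matrices of the $g_i$ acting on $\bar L$.

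\item[4.] We use Lemma \ref{lem:kernel}, so we have to evaluate the $\psi_j$ on programs and check the hypotheses.

The group $\Lambda=\psi_1(G)$ is finite. An element $x\in\Lambda$ is determined by the traces $\mathrm{tr}(xy)$, where $y$ runs over a basis of $\Q[\Lambda]$ consisting of short words. These traces are integers of absolute value at most $b$. So the elements of $\Lambda$ are small, with a small common denominator. For a program with $t$ instructions, the translation part of $\theta$ is a sum of at most $2^t$ images under $\Lambda$ of translation parts of generators. Hence $\theta$ can be evaluated in polynomial time, and case (b) applies to $j=2$.

For $j=1$ and $j=3$ we are dealing with torsion groups of rational matrices, of degrees $b$ and $n$. By Lemma \ref{lem:index} they embed modulo $q$. The primes dividing their orders are at most $b+1$ and $n+1$, respectively. So case (a) applies. For $j=1$ we find the only possible element of $\Lambda$ modulo $q$, and then compare it with $\psi_1(h)$ over $\Q$.

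For $j\geq4$ case (c) applies. For each value $g$ of the program, and for its inverse, we store $\epsilon(g)+ML$ and the action of $g$ on $\bar L$. We update these by \eqref{eq:cocycle}. The product $*$ is evaluated with the matrix exponential and logarithm, on representatives in $L_r$ with coordinates between $0$ and $M$. For $hw^{-1}$ we use \eqref{eq:hw} below.
\end{enumerate}

\begin{theorem}[Correctness and running time]\label{thm:main}
Let $G\leq\GL_n(\Q)$ be a solvable group given by generators. Then Algorithm \ref{alg:main} decides whether $h\in G$. It is deterministic. If $G$ is polycyclic, it runs in time polynomial in $s$. In general it runs in time polynomial in $s$ and $\Delta$, where $\Delta$ is any given upper bound for $[E:\Q]$.
\end{theorem}
\begin{proof}
An element of $G$ passes Step 2. Suppose that Step 2 has been passed. We always have $w\in G$, and we claim that $hw^{-1}\in\Gamma_j$ after round $j$. For $j\neq3$ this holds because $\Gamma_j=\ker\psi_j$. After round $3$ we have $hw^{-1}\in\ker\psi_3\subseteq\exp\fk$. From then on $\bar h=\bar w$, and
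\begin{equation}\label{eq:hw}
\log(hw^{-1})=\epsilon(h)*(-\epsilon(w)).
\end{equation}
The right hand side lies in $L$, so $hw^{-1}\in\exp K=\Gamma_3$. This proves the claim.

If $h\in G$, then $hw^{-1}\in G\cap\Gamma_{j-1}=H_{j-1}$ at the start of round $j$. So the algorithm returns true. Conversely, if it returns true, then
$$hw^{-1}\in\Gamma_{n+2}=\exp(K\cap ML)=\exp(MK),$$
and $h\in G$ by Theorem \ref{thm:level}.

Step 1 takes polynomial time by Sections \ref{sect:error}, \ref{sect:torus} and \ref{sect:level}. The parameter $\Delta$ enters only through Proposition \ref{prop:degree}, in Steps 2 and 3. The ring $\bar L$ is a quotient of $L_r/ML_r$, so it has a small description. The first three rounds of Step 4 are three applications of Lemma \ref{lem:kernel}. In the remaining rounds the number of normal generators grows only additively, by the last statement of that lemma. So the program stays small.
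\end{proof}

\begin{corollary}\label{cor:main}
Membership can be decided in deterministic polynomial time for each of the following classes of groups given by generators.
\begin{enumerate}
\item Polycyclic subgroups of $\GL_n(F)$, where $n$ and the number field $F$ are part of the input. These include the nilpotent subgroups of $\GL_n(F)$ and the solvable subgroups of $\GL_n(\Z)$.
\item Groups of upper triangular matrices over $\Q$, with $n$ part of the input.
\item Solvable subgroups of $\GL_n(\Q)$, with $n$ fixed.
\end{enumerate}
For arbitrary solvable subgroups of $\GL_n(\Q)$ it can be decided in time $(s\cdot n!)^{O(1)}$.
\end{corollary}
\begin{proof}
For (1) we restrict scalars to $\Q$. Finitely generated nilpotent groups are polycyclic, and by a theorem of Mal'cev so are solvable subgroups of $\GL_n(\Z)$ (\cite{segal}, Chapters 1 and 2). In (2) we have $E=\Q$, and in general $[E:\Q]\leq n!$.
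\end{proof}

\begin{remark}
Applying the test to generators decides inclusion and equality of such groups within the same bounds. The algorithm does not produce a word for $h$, because the last factor is known to lie in $G$ only through Theorem \ref{thm:level}. It has not been implemented, and we have made no effort to keep $M$ low.
\end{remark}

\section{Limits on performance}\label{sect:hard}

It is natural to ask whether $\Delta$ can be removed from the running time. We show that a flag of length $3$ already presents an obstacle, and that it lies in the corner block, which is the value of the error map of \cite{gp}. Our groups are modelled on P. Hall's example of a finitely generated group of triangular $3\times3$ matrices with centre $\Z[\frac12]$.

Let $f_1,\ldots,f_e\in\Z[X]$ be monic, with $f_i(0)$ even and non-zero, and $f_i'(0)$ odd. By Hensel's lemma $f_i$ has a unique root $\beta_i$ in $2\Z_2$. Let $v_1,\ldots,v_e\in\Z[X]^e$. All polynomials are given by their lists of coefficients.

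\begin{proposition}\label{prop:corner}
From these data we can construct, in polynomial time, generators of a solvable rational matrix group $G$ of derived length at most $3$, and matrices $h_1,\ldots,h_e$, with the following property. All $h_i$ lie in $G$ if and only if $v_1(\beta_1),\ldots,v_e(\beta_e)$ span $\Q_2^e$.
\end{proposition}
\begin{proof}
Let $B=\prod_i\Z[X]/(f_i)$ and $\xi=(X,\ldots,X)$. Then $\xi$ is invertible in $\Q B$. Define $\varphi:\Q B\to\Q^e$ by $\varphi(y)=\sum_i\mathrm{Tr}(y_iv_i)$, where the trace of $\Q[X]/(f_i)$ is applied to each coordinate. We have $\varphi(B)\subseteq\Z^e$. Write $\varphi_x(y)=\varphi(xy)$ and $Z=\Z^e+\varphi(B[\xi^{-1}])$. The maps
$$\begin{pmatrix}1&\varphi_x&z\\0&\xi^j&y\\0&0&1\end{pmatrix},\qquad x,y\in B[\xi^{-1}],\quad z\in Z,\quad j\in\Z,$$
of $\Q^e\oplus\Q B\oplus\Q$ form a group $G$ of derived length at most $3$. It is generated by the elements with a single non-zero parameter, taken from $j=1$, from a basis of $B$, or from a basis of $\Z^e$. Indeed, conjugation by the first of these yields all $x,y\in B[\xi^{-1}]$, and commutators yield the corner entries $\varphi(xy)$.

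Let $h_i$ be the matrix of the above shape with $x=y=0$, $j=0$, and $z$ equal to half the $i$-th unit vector. All $h_i$ lie in $G$ if and only if $\frac12\Z^e\subseteq Z$. Since $\Z^e\subseteq Z$, this can be checked in $\Z_2\otimes Z$.

Over $\Z_2$ we have $f_i=(X-\beta_i)f_i^*$ with $f_i^*(0)$ a unit. So $\Z_2[X]/(f_i)=\Z_2\times\Z_2[X]/(f_i^*)$. Inverting $X$ turns the first factor into $\Q_2$, and leaves the second unchanged. Hence
$$\Z_2\otimes Z=\Z_2^e+\sum_i\Q_2\,v_i(\beta_i).$$
If the $v_i(\beta_i)$ span, this is all of $\Q_2^e$. Otherwise they are killed by a linear form over $\Z_2$ with some coefficient a unit. This form is integral on $\Z_2\otimes Z$, but not on $\frac12\Z^e$.
\end{proof}

Symbolic determinant identity testing, also called Edmonds' problem, asks whether $\det(A_0+X_1A_1+\cdots+X_uA_u)$ is the zero polynomial, for given integral $t\times t$ matrices $A_i$. The idea of substituting algebraic numbers for the variables goes back to Chen and Kao (\cite{ck}).

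\begin{theorem}\label{thm:hard}
Symbolic determinant identity testing reduces, in deterministic polynomial time, to the membership problem for solvable subgroups of $\GL_n(\Q)$ of derived length at most $3$.
\end{theorem}
\begin{proof}
Consider the matrix
$$C=\begin{pmatrix}A_0&X_1A_1&\cdots&X_uA_u\\-1&1&&\\\vdots&&\ddots&\\-1&&&1\end{pmatrix}.$$
Adding the other block columns to the first one shows that $\det C$ is the given polynomial. It has degree at most $t$ in each variable, and each column of $C$ involves at most one variable.

Let $\ell_1,\ldots,\ell_u$ be the first $u$ primes greater than $t$. The polynomial $X^{\ell_i}+3X+6$ satisfies the conditions on the $f_i$ above, and it is irreducible by Eisenstein's criterion at $3$. Let $\gamma_i$ be its root in $2\Z_2$. The degrees $\ell_i$ are pairwise coprime, so $\Q(\gamma_1,\ldots,\gamma_u)$ has degree $\ell_1\cdots\ell_u$. Hence the monomials $\prod\gamma_i^{a_i}$ with $0\leq a_i<\ell_i$ are linearly independent over $\Q$. So $\det C\neq0$ if and only if the columns of $C(\gamma_1,\ldots,\gamma_u)$ span $\Q_2^{t(u+1)}$. By Proposition \ref{prop:corner} this is decided by $t(u+1)$ membership tests.
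\end{proof}

No deterministic polynomial time algorithm for Edmonds' problem is known. By \cite{ki}, such an algorithm would imply that $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$, or that the permanent has no arithmetic formulas of polynomial size. A connection between polycyclic groups and identity testing was found earlier by K\"onig and Lohrey (\cite{kl}), for elements given by straight-line programs. In Theorem \ref{thm:hard} all matrices are written out, and for such input the polycyclic case takes polynomial time by Theorem \ref{thm:main}. We do not know whether the general solvable case admits a randomized polynomial time algorithm.

\end{document}
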